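# Bose–Einstein condensation in a one-dimensional optical lattice with arbitrarily weak tunneling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a weakly interacting Bose gas in a deep one-dimensional optical lattice, described as a stack of planes coupled by a hopping amplitude $t$. We fix a positive temperature and a small coupling $g$. We prove that in the thermodynamic limit the gas is condensed, and superfluid across the planes, however small $t>0$ is. The condensate fraction lies between two powers of $t$, with exponents of order $g$. The proof reduces the many-body problem to a model of integer flows, which is then treated by a multiscale analysis.

## 1. Introduction

### 1.1 The physical motivation

A standing laser wave cuts a Bose gas into parallel planes. Aftalion and Helffer [AH] study this situation in Gross–Pitaevskii theory, for a lattice potential $\epsilon^{-2}\mathbf w(z)$. In [AH, §7.2] they arrive at the model of Snoek and Stoof [SS], in which planar gases are coupled by a hopping amplitude $t$ of order $\epsilon^{-3/2}e^{-S/\epsilon}$.

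Gross–Pitaevskii theory presupposes that a single wave function describes the whole stack. For wide planes this is not obvious. An isolated plane does not condense at positive temperature, and a deep lattice which confines in all directions can produce a Mott insulator. It is thus natural to ask whether a small enough $t>0$ destroys the coherence between the planes.

Friedel [Fr] proposed such a decoupling for layered superconductors, and Korshunov [Ko] argued against it. The scaling theory of layered XY models (see [HT], and [KTMD] for a recent study) predicts that planes whose correlations decay like $r^{-\eta}$, with $\eta$ small, order for every $t>0$. It also predicts a condensate fraction of order $t^{\eta/(2-\eta)}$. We prove the first prediction for the many-body problem, and the second up to constant factors in the exponent.

### 1.2 The model

The particles move in $\Lambda=(\mathbb R/L\mathbb Z)^2\times\mathbb Z/N\mathbb Z$, with $N$ even. The one-body operator is
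$$(h\psi)(x,j)=-\tfrac12\Delta_x\psi(x,j)+t\big(2\psi(x,j)-\psi(x,j+1)-\psi(x,j-1)\big).$$

**Assumption 1.1.** The potential $v$ on $\mathbb R^2$ is even, continuous and supported in the unit disc. Moreover $0\le v\le1$ and $v(0)>0$.

On the bosonic Fock space over $L^2(\Lambda)$ we consider
$$H=d\Gamma(h-\mu)+g\sum_{i<k}\delta_{j_i,j_k}\,v(x_i-x_k).$$
Let $Z=\operatorname{Tr}e^{-\beta H}$, let $\langle\cdot\rangle$ be the Gibbs state, and let $\mathcal N$ be the number operator. The *condensate fraction* is
$$\mathfrak f=\frac{\langle a^*(1)a(1)\rangle}{L^2N\,\langle\mathcal N\rangle}.$$
Let $Z(\varphi)$ be the partition function with the Floquet condition $\psi(x,j+N)=e^{i\varphi}\psi(x,j)$. The *stiffness across the planes* is
$$\Upsilon=-\frac{N}{\beta L^2}\,\partial_\varphi^2\log Z(\varphi)\big|_{\varphi=0}.$$
All limits below are taken as $L,N\to\infty$ with $L/N$ in a compact subset of $(0,\infty)$, the other parameters being fixed.

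### 1.3 Main results

Fix $\mu>0$ and $\beta_0>0$, and set $t_0=\min(1/4,\mu/32)$.

**Theorem 1.2.** There exist $g_0,c,C>0$, depending only on $v,\mu,\beta_0$, such that for
$$0<g\le g_0,\qquad \beta\ge\beta_0,\qquad 0<t\le t_0,$$
we have
$$c\,t^{Cg}\le\liminf\mathfrak f\le\limsup\mathfrak f\le C_\beta\,t^{cg/\beta}.\tag{1.1}$$
The constant $C_\beta$ depends in addition on $\beta$.

**Theorem 1.3.** Under the same conditions, $\liminf\Upsilon\ge c\beta^{-1}(gt)^C>0$.

The main point is that the admissible temperatures and couplings do not depend on $t$. In this range no lattice depth decouples the planes, although the condensate fraction tends to $0$ with $t$. For $\mu<0$ the one-body density matrix is bounded by that of the ideal gas, and $\mathfrak f\to0$. There is therefore a phase transition in $\mu$ for every small $t$, at one and the same temperature.

The density $\rho$ is of order $1/g$ (Lemma 2.1), and the expected planar exponent is $\eta\approx(2\pi\beta\rho)^{-1}$. At fixed $\beta$, both exponents in (1.1) thus have the predicted order in $g$.

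We do not obtain the sharp exponent. The range of $v$ is fixed, so the regime is that of weak coupling rather than that of a dilute gas. The tight-binding description in the $z$ direction is taken as the model, and there is no trap or rotation.

### 1.4 Relation with earlier work

Reflection positivity gives condensation for hard-core lattice bosons at half filling [DLS, ALSSY]. The integral in the infrared bound grows like $\log(1/t)$, so its direct use only reaches temperatures of order $1/\log(1/t)$. The recent preprints [O1, O2] prove condensation at positive temperature for homogeneous dilute gases in three dimensions. They do not treat layered systems. To our knowledge, no result uniform in the tunneling was available for an interacting Bose gas.

Such a result requires control of the vortices in each plane, up to a length which diverges as $t\to0$. For classical spins, vortices were first controlled by Fröhlich and Spencer [FS]. Other proofs are in [La, EL, AHPS], and independently diluted lattices are treated in [DG]. Our flows are bounded and live in a dependent environment, so we use a different argument.

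Several ideas are borrowed:

- the elimination of isolated defects on rapidly growing scales follows the philosophy of [FS] and [Ga];
- opposite shifts are compared as in [Pf], and shifts are deformed around bad places as in [Ri];
- the random choice of tunneling sites is related to the random paths of [BPP, GS];
- the upper bound in (1.1) adapts [MS, KT].

### 1.5 Organization of the paper

Section 2 gives local estimates for the gas and the upper bound in (1.1). Section 3 reduces the lower bounds to a statement on a discrete model. Section 4 treats this model when tunneling is strong, and Section 5 contains the multiscale analysis in the planes. Section 6 shows that weak tunneling becomes strong on large blocks.

## 2. Universal estimates for the Gibbs state

### 2.1 Notation

In Sections 2 and 3.3, $g$ is small and constants do not depend on $g,t,\beta,L,N$.

Choose $r_*$ so that the Dirichlet ground energy of $-\frac12\Delta$ in a disc of radius $r_*$ is at most $\mu/16$. Set $\ell_0=4(r_*+3)$, and let $K$ be even with $\ell=L/K\in[\ell_0,2\ell_0]$.

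A vertex $y$ of $(\mathbb Z/K\mathbb Z)^2\times\mathbb Z/N\mathbb Z$ is placed at $(\ell y_1,\ell y_2)$ in layer $y_3$. Its parity is that of $y_1+y_2$. We attach to it two sets in its layer, both centered at $y$:

- the square $\square_y$ of side $\ell$, which contains $\mathcal N_y$ particles;
- the cell $C_y$, the ball of radius $\ell$ for the norm $|x_1|+|x_2|$.

The even cells tile $\Lambda$, and so do the odd cells. If $e=(y,y')$ is a horizontal edge with midpoint $x_e$, the disc $B(x_e,r_*+3)$ lies in $C_y\cap C_{y'}$. We put
$$\Gamma(y,y')=\langle a^*(1_{C_y})a(1_{C_{y'}})\rangle .$$
This is symmetric and nonnegative, and $\langle a^*(1)a(1)\rangle$ is its sum over all even $y,y'$.

A family of events indexed by vertices, edges or plaquettes is *$p$-sparse* if any $k$ of them occur together with probability at most $p^k$. By the pigeonhole principle, each of the following operations only changes $p$ into $Cp^c$:

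- taking the union of boundedly many families;
- replacing each event by the union of those within a bounded distance;
- passing from indices separated by a fixed distance to arbitrary indices.

### 2.2 The mean density

**Lemma 2.1.** If $|\varphi|\le\mu/2$, the Gibbs state of $H+d\Gamma(\varphi)$ satisfies
$$\langle\mathcal N_y\rangle\le C/g,\qquad \langle\mathcal N(B(x,r_*+1))\rangle\ge c/g$$
for all $y$ and $x$.

*Proof.* We write $H$ for the perturbed operator. By superstability, all moments of $\mathcal N$ and $d\Gamma(h)$ are finite, which justifies the computations.

Let $\|f\|\le1$ and $n=\langle a^*(f)a(f)\rangle$. The function $s\mapsto Z^{-1}\operatorname{Tr}[e^{-(\beta-s)H}a^*(f)e^{-sH}a(f)]$ is log-convex, with end values $n$ and $n+\|f\|^2$. This gives the usual energy–entropy inequality
$$\beta\langle a^*(f)[a(f),H]\rangle\le n\log(1+1/n)\le\beta En-\log(1-e^{-\beta E}),\tag{2.1}$$
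where the second inequality holds for every $E>0$.

Let $0\le\zeta\le1$ be smooth, equal to $1$ on $\square_y$, and supported inside the concentric square of side $3\ell$. Let $(u_k,E_k)$ be the Dirichlet eigenpairs of $-\frac12\Delta$ in that square. Sum (2.1) over $f=\zeta u_k$, $E=E_k$, and use
$$\operatorname{Re}\big(\zeta^2(-\Delta)\big)=\zeta(-\Delta)\zeta-|\nabla\zeta|^2 .$$
The terms $\sum E_kn_k$ cancel. Bounding the hopping by the Cauchy–Schwarz inequality, we get
$$g\Big\langle\sum_{i\ne k}\zeta(x_i,j_i)^2\,\delta_{j_i,j_k}v(x_i-x_k)\Big\rangle\le C\max_{y'}\langle\mathcal N_{y'}\rangle+C .$$
Since $v(0)>0$, the left side is at least $g(c\langle\mathcal N_y\rangle^2-C\langle\mathcal N_y\rangle)$. Choosing a maximizing $y$ proves the upper bound.

For the lower bound, put $\nu=\langle\mathcal N(B(x,r_*+1))\rangle$. The Dirichlet restriction of $h+\varphi-\mu$ to $B(x,r_*)$ has an eigenvalue at most $-3\mu/8$. In the loop representation [Gi], count only the loops of duration $j\beta$ which stay in this disc. Since $v\le1$, Jensen's inequality for their interaction with the other loops gives
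$$\nu\ge\exp\big(j\beta(3\mu/8-gj-g\nu)\big).$$
Take $j=\lfloor\mu/8g\rfloor$. If $\nu\le j$, then $j\ge e^{j\beta_0\mu/8}$, which is false for small $g$. ∎

### 2.3 Exponential weights

For a real function $f$ on $\Lambda$, Lipschitz in $x$, let
$$\mathcal I(f)(x,j)=\tfrac12|\nabla_xf|^2+t\sum_\pm\big(\cosh(f(x,j)-f(x,j\pm1))-1\big).$$

**Lemma 2.2.** Let $0<s\le\beta$, $F_i=d\Gamma(f_i)$ and $\varphi=(f_1-f_0)/s+\mathcal I(f_0)+\mathcal I(f_1)$. Let $\langle\cdot\rangle'$ be the Gibbs state of $H'=H-d\Gamma(\varphi)$. Then
$$Z^{-1}\big\|e^{F_1}e^{-sH}e^{-F_0}e^{-(\beta-s)H}\big\|_1\le\exp\big(s\langle d\Gamma(\varphi)\rangle'\big).$$

*Proof.* Let $F(r)$ interpolate linearly between $F_0$ and $F_1$ on $[0,s]$. We have $\operatorname{Re}(e^fhe^{-f})\ge h-\mathcal I(f)$ as forms, and $\mathcal I$ is convex. Hence, at fixed particle number, $u(r)=e^{F(r)}e^{-rH}e^{-F_0}u$ satisfies
$$\frac{d}{dr}\|u(r)\|^2\le-2\langle u(r),H'u(r)\rangle.$$
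The same computation applies on $k$-th exterior powers. It bounds the product of the $k$ largest singular values of $e^{F_1}e^{-sH}e^{-F_0}$ by the corresponding product for $e^{-sH'}$. By Weyl's majorization lemma, the Schatten norms are ordered in the same way.

Hölder's inequality now bounds the left side by $(\operatorname{Tr}e^{-\beta H'}/Z)^{s/\beta}$. Finally, $\log(\operatorname{Tr}e^{-\beta H'}/Z)\le\beta\langle d\Gamma(\varphi)\rangle'$ by convexity. ∎

Take $s=\beta_0$, $f_0=0$, and for $f_1$ take $g$ times a Lipschitz cutoff of $\bigcup_{y\in A}\square_y$. Lemmas 2.1 and 2.2 give
$$\Big\langle\exp\Big(g\sum_{y\in A}\mathcal N_y\Big)\Big\rangle\le C^{|A|}.\tag{2.2}$$
Next take $f_1=-\delta\sum_{e\in A}\zeta_e$, where $\zeta_e$ is a cutoff between $B(x_e,r_*+1)$ and $B(x_e,r_*+2)$. Then $\log\langle e^{F_1}\rangle\le(-c\delta+C\delta^2)|A|/g$. Fixing $\delta$ small, we obtain for some $c_1>0$:
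$$\text{the events }\{\mathcal N(B(x_e,r_*+2))\le2c_1/g\}\text{ are }e^{-c/g}\text{-sparse}.\tag{2.3}$$

*Proof of the upper bound in (1.1).* Let $R_t=t^{-1/2}$ and let $\alpha>0$ be small. In the layer of $y$, set
$$f=\alpha\min\big(\log R_t,\ \log_+(\ell R_t/|x-\ell y|)\big),$$
and set $f=0$ elsewhere. Let $y'$ be so far from $y$ that $f=0$ on $C_{y'}$, and let $f'$ be $g$ times a cutoff of $C_y\cup C_{y'}$. With $T=a^*(1_{C_y})a(1_{C_{y'}})$, conjugation by $e^{-F}$ gives
$$\Gamma(y,y')=R_t^{-\alpha}Z^{-1}\operatorname{Tr}\big[Te^{-F'}\,e^{F'-F}e^{-\beta H}e^{F}\big],\qquad\|Te^{-F'}\|\le C/g .$$
Apply Lemma 2.2 with $s=\beta$. We have $\cosh(\alpha u)-1\le\alpha^2\cosh u$ and $tR_t^2=1$. Hence $|\varphi|\le\mu/2$, and
$$\sum_{y''}\sup_{\square_{y''}}|\varphi|\le C(g+\alpha^2\log R_t).$$
Thus $\Gamma(y,y')\le C_\beta\,g^{-1}R_t^{-\alpha+C\beta\alpha^2/g}$. Choose $\alpha=g/(2C\beta)$, sum over $y,y'$, and use $\langle\mathcal N\rangle\ge cL^2N/g$. The nearby pairs do not contribute in the limit. ∎

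### 2.4 Estimates on the paths

Let $0<\tau\le\beta_0/4$. Let $\mathbb W$ be the Feynman–Kac measure of $e^{-\tau(h-\mu)}$ on paths, with the initial point integrated over $\Lambda$. Put $\Pi=\sum_k\mathbb W^{\otimes k}/k!$. Then
$$Z=\int\Pi(d\omega)\,e^{-U(\omega)}\,\mathcal R(\omega(0),\omega(\tau)).\tag{2.4}$$
Here $U=\sum_{i<k}u_{ik}$ is the interaction integrated over $[0,\tau]$, so that $0\le u_{ik}\le g\tau$. The kernel $\mathcal R\ge0$ of $e^{-(\beta-\tau)H}$ is symmetric in each of its two groups of variables. After division by $Z$, (2.4) defines a probability on paths.

Let $\mathcal N_e^+=\sum_{|y-e|\le10}\mathcal N_y$. We call a horizontal edge $e$ *typical* if

1. at least $c_1/g$ paths stay in $B(x_e,r_*+3)$ during $[0,\tau]$;
2. $\mathcal N_e^+(0)$ and $\tau^{-1}\int_0^\tau\mathcal N_e^+(s)\,ds$ are at most $C_1/g$.

**Proposition 2.3.** For every $p>0$ one can choose $\tau$ and $C_1$ so that, for small $g$, the atypical edges are $p$-sparse.

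*Proof.* The second condition is handled by (2.2), stationarity in time and Jensen's inequality.

Call a path *wild* if during $[0,\tau]$ it jumps or moves by more than $1$. Let $X_y$ count the wild paths starting in $\square_y$. In view of (2.3) and Markov's inequality, it suffices to prove
$$\mathbb E\prod_{y\in A}X_y\le(C\sqrt\tau/g)^{|A|}.\tag{2.5}$$

Follow the paths up to time $s=\beta_0/2$. A free path is wild with probability at most $C\tau$. By the Markov property and the Cauchy–Schwarz inequality, the kernel of free wild paths of duration $s$ is at most $C\sqrt\tau\,e^{-|x-x'|}$. Drop all interactions of the counted paths during $[0,s]$. The left side of (2.5) is then at most
$$\sum_{\iota}\prod_{y\in A}\big(C\sqrt\tau\,e^{-|y-\iota(y)|}\big)\;Z^{-1}\operatorname{Tr}\big[e^{-(\beta-s)H}T_\iota^*e^{-sH}T_{\rm id}\big].$$
Here $\iota$ runs over the maps from $A$ to the vertices, and $T_\iota=\prod_{y\in A}a(1_{\square_{\iota(y)}})$.

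By the Cauchy–Schwarz inequality and convexity in $s$, the normalized trace is at most $\langle T_\iota T_\iota^*\rangle^{1/2}\langle T_{\rm id}T_{\rm id}^*\rangle^{1/2}$. With $j_z=|\iota^{-1}(z)|$,
$$T_\iota T_\iota^*\le C^{|A|}\prod_z(\mathcal N_z+1)\cdots(\mathcal N_z+j_z)\le(C/g)^{|A|}\prod_{z\in\iota(A)}j_z!\,e^{g\mathcal N_z}.$$
Ordering each fiber by distance to $z$ shows that $\prod_z j_z!\le\prod_yC(1+|y-\iota(y)|)^3$. Now (2.2) gives (2.5). ∎

## 3. Justification of the reduction to a discrete model

### 3.1 Main results

A *flow model* on a finite oriented graph consists of an integer $M$, numbers $\vartheta_e\in(0,1]$, and a $\sigma$-finite measure $\varrho$ on a space of environments $\sigma$. Each environment specifies a set of *frozen* edges, a real vector $(b_e)$ and an integer vector $(a_y)$. An integer flow $m$ has weight
$$W_\sigma(m)=e^{b\cdot m}\prod_e\psi_e(m_e),\qquad \psi_e(s)=\begin{cases}1_{s=0}&\text{if $e$ is frozen},\\ \vartheta_e^{|s|}\,1_{|s|\le M}&\text{otherwise}.\end{cases}$$
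We set
$$\mathcal Z_\sigma(q)=\sum_{\operatorname{div}m=a+q}W_\sigma(m),\qquad\mathcal Z(q)=\int\mathcal Z_\sigma(q)\,d\varrho .$$
We require $\mathcal Z(0)=1$, which defines a probability on pairs $(\sigma,m)$. The model is *$(n,p)$-good* if the events
$$\{e\text{ is frozen, or }|m_e|>M-2n\}$$
are $p$-sparse.

Two kinds of models occur.

- An *isotropic* model lives on a cubic torus, and all $\vartheta_e$ equal $1$.
- A *layered* model lives on the $K\times K\times N$ torus, with vertical edges at the odd vertices only. It has $\vartheta_e=1$ on horizontal edges and $\vartheta_e=\vartheta$ on vertical edges.

We write $\operatorname{flux}m$ for the net flow from layer $N-1$ to layer $0$. A $K'\times K'\times N$ torus is *balanced* if $1000\le K'\le N^2$ and $1000\le N\le K'^2$.

**Proposition 3.1.** For every $p>0$ there are $c,\tau>0$ such that, for small $g$, there is an $(n,p)$-good layered model with $n\ge cg^{-1/2}$ and $\vartheta=g\tau t$ for which
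$$\Gamma(y,y')\ge\frac cg\,\mathcal Z(\delta_y-\delta_{y'}),\qquad\Upsilon\ge\frac N{\beta L^2}\,\mathbb E\operatorname{Var}(\operatorname{flux}m\mid\sigma).$$
The first bound holds for all even $y\ne y'$.

**Theorem 3.2.** There are absolute constants $n_0,p_0,c,C$, and for each $\vartheta\in(0,\frac12]$ an even integer $R\le\vartheta^{-C}$, with the following property. Suppose that $K=RK'$, that $N$ is even, and that $K'\times K'\times N$ is balanced. Then every $(n,p_0)$-good layered model with $n\ge n_0$ satisfies
$$\mathcal Z(q)\,\mathcal Z(-q)\ge c\,\vartheta^{C/n^2},\qquad\mathbb E\operatorname{Var}(\operatorname{flux}m\mid\sigma)\ge cK'^2/N .$$
Here $q=\delta_y-\delta_{y'}$, where $y,y'$ are any even vertices at distance at least $1000R$.

### 3.2 Proof of Theorems 1.2 and 1.3

Apply Proposition 3.1 with $p=p_0$. For large $L$ we may choose $K$ to be a multiple of $R$, and the torus $K'\times K'\times N$ is then balanced. Since $\Gamma$ is symmetric, Theorem 3.2 gives, for distant even vertices,
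$$\Gamma(y,y')\ge cg^{-1}(g\tau t)^{Cg}\ge c'g^{-1}t^{Cg}.$$
Sum over $y,y'$ and use $\langle\mathcal N\rangle\le CL^2N/g$. This proves the lower bound in (1.1). Similarly $\Upsilon\ge c/(\beta R^2)$, which proves Theorem 1.3. ∎

### 3.3 Proof of Proposition 3.1

We use the following device several times. If a density contains a factor $\Theta\ge\underline\Theta\ge0$, we write $\Theta=\underline\Theta+(\Theta-\underline\Theta)$. This amounts to placing an independent *mark* with probability $1-\underline\Theta/\Theta$.

Fix $\tau$ and $C_1$ by Proposition 2.3, with a sparsity parameter much smaller than $p$. Constants may now depend on them. Put $M=\lfloor\delta g^{-1/2}\rfloor$ and $n=\lfloor\delta M\rfloor$, with $\delta$ small.

*Types of paths.* Orient each horizontal edge $e=(y,y')$ from its even end $y$. A path has *type $e$* if it starts in $C_y$, stays within horizontal distance $2\ell$ of $x_e$, and does one of the following:

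- it makes no jump and ends in $C_{y'}$;
- it makes one jump and ends in the cell just above or below $C_{y'}$. We allow this only when $y'=y+(1,0,0)$.

A path has at most one type. The kernel $k(x,x')$ of the paths of the first kind lies between two positive constants. Put $F=1/k$ on these paths and $F=g/k$ on the jumping ones, with $k$ evaluated at the horizontal endpoints. Under $F\,\mathbb W$ the endpoints are distributed by Lebesgue measure, multiplied by $\vartheta=g\tau t$ in case of a jump.

*Selection.* Independently for each $e$, draw $\alpha_e$ uniformly in $\{2M,\dots,4M\}$. Then draw an ordered $\alpha_e$-tuple of distinct paths of type $e$, with probability
$$Z_e^{-1}\prod_iF(\omega_i)e^{U_i},\qquad U_i=\sum_{k\ne i}u_{ik}.$$
If there are too few paths, select none and mark $e$. Selected paths are *active*, and the others *passive*.

Split $U=U_{pp}+U_{ap}+U_{aa}$ accordingly. The sum of the $U_i$ over active paths is $U_{ap}+2U_{aa}$. Up to a constant, the measure (2.4) therefore becomes
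$$\Pi(d\omega^{\rm pass})\,e^{-U_{pp}}\,\mathcal R\ \prod_e(F\,\mathbb W)^{\otimes\alpha_e}\,e^{U_e}Z_e^{-1}.\tag{3.1}$$
Here $U_e\in[0,CgM^2]$ is half the sum of $u_{ik}$ over active $i$ of type $e$ and active $k\neq i$.

Let $S_e$ be the sum of $Fe^{U_i}$ over the passive paths of type $e$, computed without the active paths. Let $\bar U_e=g\int_0^\tau\mathcal N_e^+$, also computed without them. For a suitable $C_0$, and whatever the active paths are,
$$Z_e\le\bar S_e^{\,\alpha_e},\qquad\bar S_e:=e^{C_0gM}\big(S_e+C_0Me^{\bar U_e}\big).$$
Hence $\Theta_e=e^{U_e}\bar S_e^{\,\alpha_e}/Z_e\ge1$. This factor depends only on the passive paths and on the active paths of edges within distance $10$ of $e$.

Call $e$ *normal* if $S_e\ge c_2/g$ and $\bar U_e\le C_1\tau$. We choose $c_2$ so that typical edges are normal. On a normal edge each selection weight is at most $C$. Hence $Z_e\ge(S_e-CM)^{\alpha_e}$ and
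$$\Theta_e\le e^{CgM^2}\le e^{C\delta^2}.$$

*Freezing.* Let $I_e$ be the indicator that all of the following hold:

- $e$ is normal;
- in its tuple, upward jumps come first and downward jumps come last;
- each vertical edge available to its paths is used by at most $M$ active paths, all in one direction.

Mark $e$ with probability $1-I_e/\Theta_e$. Freeze the horizontal edges within distance $10$ of a mark, and the vertical edges available to their paths.

Let $\sigma$ record the passive paths, the marks, all data of frozen horizontal edges, and the net flows on frozen vertical edges. Let it also record, cell by cell, the initial and the final points of the remaining active paths, without saying how they are paired.

The active paths define a flow. It equals $\alpha_e$ on horizontal edges, and the net number of jumps on vertical edges. Its divergence counts initial and final points, so it is determined by $\sigma$.

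Conversely, take any values $\alpha_e\in[2M,4M]$ and $m_e\in[-M,M]$ on the unfrozen horizontal and vertical edges. They correspond to exactly one pattern of jumps allowed by the indicators $I_e$. The endpoints carry Lebesgue measure and $\mathcal R$ is symmetric. By (3.1), the weight of the flow is therefore a function of $\sigma$ times
$$\prod\bar S_e^{-\alpha_e}\prod\vartheta^{|m_e|}.$$
Set $m_e=\alpha_e-3M$ on horizontal edges and subtract the frozen values. We obtain a layered model.

On a typical edge, the jumping paths have total selection weight at most $C$. One of them is therefore selected with probability at most $CgM$. Also, $|m_e|>M-2n$ has probability at most $C\delta$ on a horizontal edge. These choices, and the marks, are conditionally independent. Hence the model is $(n,p)$-good for small $\delta$ and $g$.

*The two inequalities.* We have
$$Z\,\Gamma(y,y')=\int\Pi(d\omega)\,e^{-U}\sum_{i:\,\omega_i(0)\in C_y}\int_{C_{y'}}\mathcal R\big((\omega(0)\setminus\omega_i(0))\cup x,\ \omega(\tau)\big)\,dx .$$
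Perform the same selection and marking. For fixed $\omega$, a given path is active on a normal edge with probability at most $CgM$. So $Z\Gamma$ is at least $(CgM)^{-1}$ times the contribution in which $i$ is active on an unfrozen edge.

In that contribution there are at least $2M$ choices of $i$, and $\omega_i(0)$ integrates to $|C_y|$. Define $\sigma$ using the points which occur in $\mathcal R$. The flow then has divergence $a+\delta_y-\delta_{y'}$ and weight $W_\sigma$. This proves the first inequality.

Finally, $\Upsilon=\frac N{\beta L^2}\mathbb E\mathcal W^2$, where $\mathcal W$ is the net number of jumps from layer $N-1$ to layer $0$ during $[0,\beta]$. Given $\sigma$, the variable $\mathcal W-\operatorname{flux}m$ is independent of $m$. This proves the second inequality. ∎

## 4. The discrete model with strong tunneling

From now on, constants are absolute.

### 4.1 From integer flows to real flows

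Let $\mathcal F$ be the set of all plaquettes in the isotropic case, and of the horizontal plaquettes in the layered case. Let $\mathcal E$ be the set of their edges, and let $\partial$ be the boundary map. The set
$$\Omega=\{\eta=(\xi,\theta):\ \xi\text{ a real flow},\ \theta\in(\mathbb R/\mathbb Z)^{\mathcal F},\ \xi\equiv\partial\theta\bmod1\}$$
is a group. It is parametrized by $\xi=m+\partial u$, $\theta=u$, with $m$ an integer flow and $u\in[0,1)^{\mathcal F}$. Its Haar measure is counting measure times Lebesgue measure.

Fix a nondecreasing $C^2$ function $\chi$, equal to $0$ for $s\le0$, to $s^4$ for small $s>0$, and to $1$ for $s\ge1$. Put $\chi_n(s)=\chi((M-2-|s|)/n)$.

A *representation* of the model is a random transformation of $m$ into a point $\eta\in\Omega$ and a label from a finite set. It is defined for flows of every divergence, and it preserves the divergence and the flux. For each $\sigma$ and each label, the image of $W_\sigma$ must have a density of the form
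$$w(\eta)=e^{b\cdot\xi}\prod_{e\in\mathcal E\setminus D}\chi_n(\xi_e)\prod_{e\notin\mathcal E}\psi_e(\xi_e)\ \Psi(\xi|_D,\theta|_P),\qquad\Psi\ge0 .\tag{4.1}$$
The sets $D\subset\mathcal E$ and $P\subset\mathcal F$ are determined by the label. We call the plaquettes of $P$ *pinned*.

To construct a first representation, draw independent $u_f\in[0,1)$ with density proportional to $\exp(u_f\,b\cdot\partial1_f)$. This turns $e^{b\cdot m}$ into $e^{b\cdot\xi}$. Since $|\xi_e-m_e|\le2$, we have $\psi_e(m_e)\ge\chi_n(\xi_e)$ on the unfrozen edges of $\mathcal E$. Mark these edges with probability $1-\chi_n(\xi_e)$.

Let $D_0$ consist of the marked or frozen edges of $\mathcal E$, and let $P_0$ consist of the plaquettes containing them. Then (4.1) holds. For an $(n,p)$-good model with $n\ge4$, the set $P_0$ is $Cp^c$-sparse.

Set $Y_e=\max\big(1,\ n/(M-2-|\xi_e|)_+\big)$. We shall use two facts.

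**(Y1)** Given $(\sigma,\eta)$, the variables $Y_e1_{e\notin D_0}$, $e\in\mathcal E$, are independent and have bounded fourth moments. This holds because $\chi(s)\le Cs^4$.

**(Y2)** If $\xi_e$ changes by at most $n/(2Y_e)$, then $Y_e$ at most doubles, and $|(\log\chi_n)''|\le CY_e^2/n^2$ along the way.

### 4.2 Long-range order in the isotropic model

**Proposition 4.1.** There are $n_1,p_1$ such that every $(n_1,p_1)$-good isotropic model on a balanced torus satisfies
$$\int_{\Sigma'}\sqrt{\mathcal Z_\sigma(q)\mathcal Z_\sigma(-q)}\,d\varrho\ge\tfrac14,\qquad\mathbb E\operatorname{Var}(\operatorname{flux}m\mid\sigma)\ge cK'^2/N .$$
Here $q=\delta_y-\delta_{y'}$ is arbitrary, and $\Sigma'$ is any set of environments of probability at least $3/4$.

*Proof.* By Fourier series, the effective resistances of the torus are at most $C(1+N/K'^2+(\log K')/N)\le C$. So there is a real flow $A^0$ with divergence $q$ and $\|A^0\|_2\le C$. Adding constant flows of bounded norm, we make its fluxes in the three directions integers. Then $(A^0,\phi)\in\Omega$ for some $\phi$.

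We modify this element so that it vanishes on $D_0$ and $P_0$. On the dual lattice, $\phi$ is a $1$-cochain, flows are $2$-cochains, and both $\partial$ and $\operatorname{div}$ are the coboundary $d$. Split $P_0$ into connected clusters $X$ of dual edges, and let $\hat X$ be the smallest box containing $X$.

A given dual vertex lies in a cluster of diameter at least $s$ with probability at most $(Cp_1^c)^s$. So, with probability close to $1$, no box $\hat X$ wraps around the torus or contains $y$ or $y'$.

On this event $A^0=d\alpha^X$ in $\hat X$, with $|\alpha^X|\le\sum_{e\in\hat X}|A_e^0|$ in an axial gauge. Moreover $\phi-\alpha^X\equiv d\lambda^X\bmod1$ in $\hat X$. Let $\alpha$ and $\lambda$ equal $\alpha^X$ and $\lambda^X$ on the edges and vertices of each cluster $X$, and vanish elsewhere. Then
$$\hat A=(A,\phi'):=(A^0-d\alpha,\ \phi-\alpha-d\lambda)\in\Omega$$
satisfies $A|_{D_0}=0$, $\phi'|_{P_0}=0$ and $\operatorname{div}A=q$.

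The tail bound gives $\|A_e\|_{L^4(\mathbb P)}\le C\sum_{e'}e^{-|e-e'|}|A^0_{e'}|$. With (Y1), it follows that $\mathbb E\sum_{e\notin D_0}Y_e^2A_e^2\le C$. So there is an event $G$ of probability at least $3/4$ on which $\hat A$ is defined and this sum is at most $C'$. If $n_1$ is large, (Y2) gives on $G$
$$w(\eta+\hat A)\,w(\eta-\hat A)\ge\tfrac14w(\eta)^2.\tag{4.2}$$
The shift $\hat A$ depends only on the label. By invariance of the Haar measure and the Cauchy–Schwarz inequality,
$$\sqrt{\mathcal Z_\sigma(q)\mathcal Z_\sigma(-q)}\ge\tfrac12\mathcal Z_\sigma(0)\,\mathbb P(G\mid\sigma).$$
Integrating over $\Sigma'$ proves the first claim.

For the second, start from the constant vertical flow of flux $j=\lfloor K'/\sqrt N\rfloor$, whose norm is at most $1$. Put $T=\operatorname{flux}m-\mathbb E(\operatorname{flux}m\mid\sigma)$. The shifts $\pm\hat A$ map $\{|T|<j/2\}$ into disjoint parts of its complement. By (4.2), $w(\eta+\hat A)+w(\eta-\hat A)\ge w(\eta)$ on $G$. Hence
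$$\mathbb P(|T|\ge j/2)\ge\mathbb P(G,\ |T|<j/2),$$
and so $\mathbb P(|T|\ge j/2)\ge3/8$. ∎

## 5. Multiscale analysis in the planes

### 5.1 Main result

We now take a layered model. Distances are measured inside a layer, and are infinite between different layers. We view a layer as the continuous torus $(\mathbb R/K\mathbb Z)^2$, identify plaquettes and edges with their centers, and write $e^*$ for the segment dual to $e$. Let
$$r_{k+1}=r_k^{3/2},\qquad s_k=r_k^{5/4}.$$
Let $\zeta$ be equal to $1$ on $[0,1]$, to $0$ on $[2,\infty)$, and affine in between.

Pinned plaquettes only allow integer shifts of $\theta$. The next proposition removes almost all of them, at the price of enlarging $D$.

**Proposition 5.1.** For every large $r_0$ there are $n_0,p_0$ such that each $(n,p_0)$-good layered model with $n\ge n_0$ has a sequence of representations, defined as long as $r_k\le K/100$. Their sets $D_k$ increase, their sets $P_k$ decrease, and the following holds.

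1. Outside $D_k$, the flow $\xi$ keeps its initial value.
2. If the points of $S$ have mutual distances larger than $5r_k$, then $\mathbb P(S\subset P_k)\le r_k^{-30|S|}$.
3. The label determines a $2$-Lipschitz map $\pi_k$ of each layer into itself, which moves points by at most $r_k/2$. It is constant on $e^*$ for every $e\in D_k$ not bordering $P_k$.
4. Suppose that $\operatorname{dist}(y,P_j)>r_{j+1}$ for all $j<k$. Then $|\pi_k(x)-y|\ge|x-y|/2$ for all $x$. Moreover $\pi_k$ is homotopic to the identity through maps preserving the complement of every such $y$.

### 5.2 Proof of Proposition 5.1

We start from §4.1, with $\pi_0$ the identity and $p_0$ small. Suppose that stage $k$ has been constructed. Each label includes the earlier ones.

*Step 1: geometry.* An *island* is a nonempty set $I\subset P_k$ of diameter at most $5r_k$, at distance more than $r_{k+1}$ from $P_k\setminus I$. Choose a point $z_I$ in each island. We obtain $D_{k+1}$ by adding to $D_k$ the horizontal edges of the discs $B(z_I,s_k)$.

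Let $\varpi$ collapse each disc $B(z_I,2s_k)$ to its center, be the identity outside the discs $B(z_I,r_{k+1}/2)$, and be radially affine in between. It moves points by at most $2s_k$, and its Lipschitz constant is $(1-4r_k^{-1/4})^{-1}$. Put $\pi_{k+1}=\varpi\circ\pi_k$.

Property 3 follows because $\sum r_k^{-1/4}$ is small. For property 4, note that $\varpi$ moves each point by at most $4r_k^{-1/4}$ times its distance to $y$. We can therefore use the straight-line homotopy.

Let $\rho_i=8^ir_k$ for $1\le i\le i_k$, where $i_k$ is maximal with $3\rho_{i_k}\le s_k$. Then $i_k\ge\frac1{10}\log r_k$. Define functions on plaquettes by
$$u_{I,i}(f)=\zeta\big(|\pi_k(f)-z_I|/\rho_i\big).$$
Each $u_{I,i}$ equals $1$ on $I$ and $0$ on $P_k\setminus I$. Its boundary $\partial u_{I,i}$ vanishes on $D_k$ and is bounded by $2/\rho_i$. It is supported in the annulus $\rho_i/2<|e-z_I|<3\rho_i$, and these annuli are disjoint.

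*Step 2: the transformation.* Draw independent uniform variables $S_{I,i}\in[0,1)$, and set
$$\eta'=\eta+\sum_{I,i}S_{I,i}\,(\partial u_{I,i},u_{I,i}).$$
For $s\in[0,1)$ put
$$\varphi_{I,i}(s)=e^{-s\,b\cdot\partial u_{I,i}}\prod_{e\in\operatorname{supp}\partial u_{I,i}}\chi_n\big(\xi'_e-s(\partial u_{I,i})_e\big).$$
Let $F_I$ be the convolution of $\varphi_{I,1},\dots,\varphi_{I,i_k}$ on $\mathbb R/\mathbb Z$. It depends only on $\xi'|_{D_{k+1}}$. In the density of $\eta'$, the factor $\Psi$ and the cutoffs on the shifted edges are replaced by
$$\int\prod_IF_I(c_I)\ \Psi\Big(\xi'|_{D_k},\ \theta'|_{P_k}-\sum_Ic_I1_I\Big)\prod_Idc_I ,\tag{5.1}$$
where $c_I=\sum_iS_{I,i}\bmod1$.

We *release* each island independently, with probability $\min F_I/F_I(c_I)$. Let $P_{k+1}$ be $P_k$ without the released islands.

For a released island, $F_I$ in (5.1) is replaced by the constant $\min F_I$. The integral is then invariant under a common rotation of $\theta'|_I$. It thus depends on $\theta'|_I$ only through differences, and these are determined by $\xi'$ in $B(z_I,s_k)$. For the other islands, $F_I$ is replaced by $F_I-\min F_I\ge0$. Hence (4.1) holds with $D_{k+1}$ and $P_{k+1}$, and property 1 is clear.

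*Step 3: islands are released with high probability.* We choose a small absolute constant $\delta$, then a large integer $Q$, and then $n_0$ large. For an annulus, with $u=u_{I,i}$, let
$$\Phi(s)=s\,b\cdot\partial u+\sum_{e\in\operatorname{supp}\partial u}\log\chi_n\big(\xi_e+s(\partial u)_e\big).$$

Call the annulus *rough* if $\sum Y_e^2>\delta^{-2}\rho_i^2$, the sum running over its edges outside $D_k$. By property 1, (Y1) and Markov's inequality, $j$ fixed disjoint annuli are all rough with probability at most $\delta^j$. If the annulus is not rough, (Y2) gives $|\Phi''|\le Q^{-2}$ on $[-Q,Q]$.

Call an annulus which is not rough *steep* if $|\Phi'(0)|>\delta/2$, and *flat* otherwise. On a steep annulus, $\Phi(\pm Q)-\Phi(0)\ge Q\delta/2-1$ for one of the signs.

Shifts by integer multiples of the $u_{I,i}$ leave $\Psi$ unchanged. For any family of annuli and signs, invariance of the Haar measure therefore gives
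$$\mathbb E\Big[\prod e^{\Phi(\pm Q)-\Phi(0)}\ \Big|\ \sigma,\text{ label}\Big]\le1 .$$
So, given the label, $j$ annuli are all steep with probability at most $(2e^{1-Q\delta/2})^j\le\delta^j$.

On a flat annulus, $|\Phi'|\le\delta$ on $[-1,1]$. The normalized function $\varphi_{I,i}$ is then uniformly within $2\delta$ of $1$. For probability densities on the circle, $F*F'-1=(F-1)*(F'-1)$, and convolution does not increase $\|F-1\|_\infty$. Hence an island with at least $i_k/3$ flat annuli is kept with conditional probability at most $2(2\delta)^{i_k/3}$.

An island which is kept therefore falls into one of three cases: a third of its annuli are rough, a third are steep, or this last unlikely event occurs. In the first case we also sum over the $Cr_k^2$ possible centers near a given point. Each case costs at most
$$Cr_k^2\,2^{i_k}(2\delta)^{i_k/3}\le r_k^{-2000}$$
per island, jointly over islands, if $\delta$ is small enough. Consequently, $j$ given points with mutual distances larger than $5r_{k+1}$ all lie in kept islands with probability at most $r_k^{-600j}$.

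*Step 4: the induction.* Suppose that $x\in P_k$ lies in no island. Then $P_k\cap B(x,2r_{k+1})$ contains two points more than $5r_k$ apart, since otherwise this set would be an island. There are at most $Cr_k^6$ choices for such a pair.

Let $S$ have mutual distances larger than $5r_{k+1}$. Pairs attached to different points of $S$ are then more than $5r_k$ apart. If $S\subset P_{k+1}$, either a tenth of its points lie in kept islands, or nine tenths lie in no island. Hence
$$\mathbb P(S\subset P_{k+1})\le2^{|S|}\Big(r_k^{-60|S|}+(Cr_k^{-54})^{0.9|S|}\Big)\le r_k^{-45|S|}=r_{k+1}^{-30|S|}.$$
This is property 2 at stage $k+1$. ∎

## 6. The tunneling effect: proof of Theorem 3.2

We construct an isotropic model on large blocks and apply Proposition 4.1. The constants are chosen in the following order:

1. an integer $M'\gg n_1$;
2. large $\lambda$ and $r_0$, and small $\kappa>0$;
3. large $n_0$ and small $p_0$.

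Let $k$ be minimal with $r_k^\kappa\ge\vartheta^{-4}$, and put $R=2\lceil r_k\rceil$. Then $R\le\vartheta^{-C}$. We use the representation at stage $k$, and write $D,P,\pi$ for its data.

### 6.1 Flows between blocks

A vertex $y$ is *clear* if $\operatorname{dist}(y,P_j)>\min(r_{j+1},10R)$ for all $j\le k$. It is *$\lambda$-regular* for $\xi$ if, in its layer,
$$\sum_{e\notin D,\ |e-y|\le s}Y_e^2\le\lambda s^2\qquad\text{for }1\le s\le10R .$$

Consider $j$ fixed vertices with mutual distances at least $50R$. By (Y1) and Chebyshev's inequality on dyadic scales, they are all irregular with probability at most $(C/\lambda)^j$.

If none of them is clear, then for some $i$ at least $\frac14(\frac34)^ij$ of them fail the condition at scale $i$. By property 2, this has probability at most
$$\sum_i2^j\,r_i^{-\frac{26}4(\frac34)^ij}\le r_0^{-5j}.\tag{6.1}$$

Let $y,y'$ be clear vertices of one layer with $|y-y'|\le R$. In complex notation, set
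$$\phi(x)=\frac1{2\pi}\zeta\Big(\frac{|x-y|}{2R}\Big)\arg\frac{x-y}{x-y'}\bmod1,\qquad\gamma_y=\frac1{2\pi}\zeta\Big(\frac{|x-y|}{2R}\Big)\,d\arg(x-y).$$
The argument in $\phi$ is cut along the segment $[y,y']$. Define flows by
$$J_{y,y'}(e)=\int_{\pi(e^*)}d\phi,\qquad G_y(e)=\int_{\pi(e^*)}\gamma_y .$$
Then $\hat J_{y,y'}=(J_{y,y'},\phi\circ\pi)$ belongs to $\Omega$. By property 4 its divergence is $\delta_y-\delta_{y'}$, for the appropriate orientation convention.

By property 3, $J_{y,y'}$ and $G_y$ vanish on $D$, and $\phi\circ\pi$ vanishes on $P$. They are supported within distance $5R$ of $y$, and
$$|G_y(e)|\le C/|e-y|,\qquad|J_{y,y'}-G_y+G_{y'}|\le C/R.\tag{6.2}$$

Divide the layers into $R\times R$ blocks $V$, each with an even central vertex $o_V$. The blocks form a balanced cubic torus. In each block, fix two squares of side about $R/8$, at distance at least $R/8$ from each other and from the boundary. Assign these two *zones* alternately to the successive vertical edges of the block torus.

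We now define *tokens* on an edge $\mathbf e=(V,V')$ of the block torus.

- If $\mathbf e$ is horizontal, there is one possible token. Its shift is $\hat A=\hat J_{o_V,o_{V'}}$.
- If $\mathbf e$ is vertical, a token is a vertical edge $(x,x')$ in the zone of $\mathbf e$. Its shift is $\hat A=\hat J_{o_V,x}+1_{(x,x')}+\hat J_{x',o_{V'}}$.

A token is *admissible* if its two or four vertices are clear and its vertical edge, if any, is not frozen. Its shift is then defined and has divergence $\delta_{o_V}-\delta_{o_{V'}}$. It is *$\lambda$-regular* if its vertices are, and $Y_e^2\le\lambda$ on its vertical edge.

Let $A$ be the flow part of $\hat A$ minus $G_{o_V}-G_{o_{V'}}$. This removes the singularities at the centers. By (6.2), on horizontal edges $|A(e)|\le C/R$ for a horizontal token. For a vertical token $|A(e)|\le C/|e-x|$ in its two layers, with the distance measured horizontally.

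For two tokens on the same vertical block edge, put
$$\Lambda_{ij}=\log\frac{3R}{1+|x_i-x_j|}.$$
For all other pairs put $\Lambda_{ij}=1$. Summing over dyadic annuli shows that admissible $4\lambda$-regular tokens satisfy
$$Y_e|A_i(e)|\le C\sqrt\lambda,\qquad\sum_{e\text{ horizontal}}Y_e^2\,|A_i(e)|\,|A_j(e)|\le C\lambda\Lambda_{ij}.\tag{6.3}$$

### 6.2 The model on the blocks

Say that a block and a block edge are *near* if their distance in the block torus is at most $10$. Let $\nu$ be the number of blocks near an edge.

Independently for each $\mathbf e$, and independently of everything else, draw a number $k_{\mathbf e}\in\{0,\dots,2M'\}$ and a list of $k_{\mathbf e}$ tokens. Relative to a uniform $k_{\mathbf e}$ and independent uniform tokens, we give this draw a density proportional to
$$e^{\kappa\nu\Lambda_{\mathbf e}},\qquad\Lambda_{\mathbf e}=\sum_{i<j\text{ on }\mathbf e}\Lambda_{ij}.\tag{6.4}$$
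This small attraction will cancel the logarithmic interaction between tokens.

Under the uniform law, $\Lambda_{\mathbf e}$ has an exponential moment bounded independently of $R$. So, as $\kappa\to0$, the tilted law tends to the uniform one in total variation, and $\kappa\Lambda_{\mathbf e}\to0$ in probability. Both limits are uniform in $R$.

If $\mathbf e$ carries an inadmissible token, we freeze it and omit its tokens in what follows. Set
$$\eta^0=\eta-\sum_i\hat A_i,\qquad a'=\operatorname{div}k,\qquad\xi^0=\xi-\sum_iA_i .$$
Then $\xi^0$ is the flow part of $\eta^0$ plus $\sum_Va'_VG_{o_V}$. We use $\eta^0$ as the new Haar variable. Given $\sigma$ and the label, the pair $(\eta^0,a')$ determines $\xi^0$, the factor $\Psi$ and the divergence of $\xi$.

The remaining factors of (4.1) can be grouped by blocks as
$$\prod_Vw_V\Big(\xi^0+\sum_iA_i\Big),$$
where $w_V$ is the product of the one-edge factors of the edges starting in $V$. It involves only tokens near $V$.

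If the token $i$ is $4\lambda$-regular for $\xi^0$ and $w_V(\xi^0)>0$, put $z_V(i)=w_V(\xi^0+A_i)/w_V(\xi^0)$. Otherwise put $z_V(i)=0$. Define
$$\underline w_V=e^{-\kappa\Lambda_V}\,w_V(\xi^0)\prod_{i\text{ near }V}z_V(i),\qquad\Lambda_V=C_*M'^2+\sum_{\mathbf e\text{ near }V}\Lambda_{\mathbf e}.$$
Here $C_*$ is chosen so that $\Lambda_V$ dominates the sum of $\Lambda_{ij}$ over all pairs near $V$. We claim that
$$\underline w_V\le w_V(\xi),\qquad\text{and}\qquad w_V(\xi)\le e^{2\kappa\Lambda_V}\underline w_V\quad\text{if }\underline w_V>0.\tag{6.5}$$

To see this, assume $\underline w_V>0$. The logarithm of $w_V(\xi)/\big(w_V(\xi^0)\prod z_V(i)\big)$ is a sum, over pairs $i<j$, of mixed second differences of $\log w_V$ in the directions $A_i,A_j$. There are two contributions.

- By (6.3) and (Y2), the horizontal edges contribute at most $C\lambda\Lambda_{ij}/n^2\le\kappa\Lambda_{ij}/2$ in absolute value.
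- A vertical edge contributes only when the two tokens coincide. Its flow stays in $[-M,M]$, so it contributes at most $2\log(1/\vartheta)\le\frac\kappa2\log R\le\kappa\Lambda_{ij}/2$.

This proves (6.5).

Mark $V$ with probability $1-\underline w_V/w_V(\xi)$, and freeze the block edges near a mark. Let $\sigma'$ record $\sigma$, the label, $\eta^0$, $a'$, the marks, and the frozen block edges with their tokens.

For an unfrozen $\mathbf e$, the $\nu$ factors $e^{-\kappa\Lambda_{\mathbf e}}$ cancel (6.4) exactly. Summing over its tokens therefore gives $\bar z_{\mathbf e}^{\,k_{\mathbf e}}$, where $\bar z_{\mathbf e}$ is the average over one token of
$$1_{\text{admissible}}\prod_{V\text{ near }\mathbf e}z_V .$$
This is a function of $\sigma'$. If it vanishes, then $k_{\mathbf e}=0$ and we freeze $\mathbf e$. The only remaining constraint is $\operatorname{div}k=a'$. Thus the variables $k_{\mathbf e}-M'$ form an isotropic flow model. We denote its data by primes.

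This model is $(n_1,p_1)$-good, for the following reasons.

- The events $|k_{\mathbf e}-M'|>M'-2n_1$ are independent and unlikely.
- The tokens are independent of the configuration. So the block edges carrying an inadmissible token, or one which is not $\lambda$-regular for $\xi$, are as sparse as we wish. This follows from (6.1), the estimate preceding it, and the hypothesis on the vertical edges.
- Suppose there is no such block edge within distance $50$ of $V$. By (6.3) and (Y2), $w_V(\xi^0)>0$ and the tokens near $V$ are $4\lambda$-regular for $\xi^0$. Then (6.5) shows that $V$ is marked with probability at most $2\kappa\Lambda_V$. This is small outside a sparse family of events.

### 6.3 End of the proof

The flux of $m$ equals that of $k$, up to a function of $\sigma'$. Since $\sigma'$ determines $\sigma$, Proposition 4.1 gives the variance bound of Theorem 3.2.

Now let $y\in V$ and $y'\in V'$ be as in the theorem, and put $q'=\delta_V-\delta_{V'}$. Let $\Sigma'$ be the event that

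- the vertices $y,y',o_V,o_{V'}$ are clear and $4\lambda$-regular for $\xi^0$;
- no block within distance $10$ of $V$ or $V'$ is marked.

By the preceding estimates, $\mathbb P(\Sigma')\ge3/4$. Put $A_y=J_{y,o_V}+G_{o_V}$, and define $A_{y'}$ in the same way. These flows are horizontal, and $|A_y(e)|\le C/|e-y|$ by (6.2).

In the integral for $\mathcal Z(\pm q)$, restrict to labels for which the four vertices are clear. Draw the tokens as before, and use the variables
$$\eta^0=\eta\mp(\hat J_{y,o_V}-\hat J_{y',o_{V'}})-\sum_i\hat A_i,\qquad a'=\operatorname{div}k\mp q'.$$
They satisfy the same divergence condition as in §6.2. With $\xi^0$ the same function of $(\eta^0,a')$, we now have
$$\xi=\xi^0+\sum_iA_i\pm(A_y-A_{y'}).$$

The factors of blocks far from $V$ and $V'$ are unchanged, and we expand them as before. For each of the boundedly many other blocks $X$, put
$$z_X^\pm=w_X\big(\xi^0\pm(A_y-A_{y'})\big)/w_X(\xi^0).$$
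On $\Sigma'$, the sum in (6.3) for $A_y$ paired with itself or with a regular token is at most $C\lambda\log R$. The same holds for $A_{y'}$. The proof of (6.5) therefore gives
$$w_X(\xi)\ge R^{-C/n^2}z_X^\pm\,\underline w_X,\qquad z_X^+z_X^-\ge R^{-C/n^2}.$$
Let $z^\pm=\prod_Xz_X^\pm$, which is a function of $\sigma'$. We obtain
$$\mathcal Z(\pm q)\ge R^{-C/n^2}\int_{\Sigma'}z^\pm\,\mathcal Z'_{\sigma'}(\pm q')\,d\varrho'.$$
The Cauchy–Schwarz inequality and Proposition 4.1 yield $\mathcal Z(q)\mathcal Z(-q)\ge\frac1{16}R^{-C/n^2}$. Since $R\le\vartheta^{-C}$, this proves Theorem 3.2, and with it Theorems 1.2 and 1.3. ∎

## References

[AH] A. Aftalion, B. Helffer, *On mathematical models for Bose–Einstein condensates in optical lattices (expanded version)*, arXiv preprint (2008).

[AHPS] M. Aizenman, M. Harel, R. Peled, J. Shapiro, *Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models*, arXiv:2110.09498.

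[ALSSY] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, *Bose–Einstein quantum phase transition in an optical lattice model*, Phys. Rev. A 70 (2004).

[BPP] I. Benjamini, R. Pemantle, Y. Peres, *Unpredictable paths and percolation*, Ann. Probab. 26 (1998).

[DG] P. Dario, C. Garban, *Phase transitions for the XY model in non-uniformly elliptic and Poisson–Voronoi environments*, arXiv:2311.16546.

[DLS] F. Dyson, E. H. Lieb, B. Simon, J. Stat. Phys. 18 (1978), 335.

[EL] D. van Engelenburg, M. Lis, *An elementary proof of phase transition in the planar XY model*, Comm. Math. Phys. 399 (2023).

[Fr] J. Friedel, J. Physique 49 (1988), 1561.

[FS] J. Fröhlich, T. Spencer, Comm. Math. Phys. 81 (1981), 527.

[Ga] P. Gács, *Reliable computation with cellular automata*, J. Comput. System Sci. 32 (1986).

[Gi] J. Ginibre, *Some applications of functional integration in statistical mechanics*, Les Houches lectures (1970).

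[GS] C. Garban, T. Spencer, *Continuous symmetry breaking along the Nishimori line*, J. Math. Phys. 63 (2022).

[HT] S. Hikami, T. Tsuneto, Prog. Theor. Phys. 63 (1980), 387.

[Ko] S. E. Korshunov, Europhys. Lett. 11 (1990), 757.

[KT] T. Koma, H. Tasaki, Phys. Rev. Lett. 68 (1992), 3248.

[KTMD] R. Kracht, A. Trombettoni, I. Maccari, N. Defenu, *Crossover and critical behavior in the layered XY model*, arXiv:2603.19351.

[La] P. Lammers, *Height function delocalisation on cubic planar graphs*, Probab. Theory Related Fields 182 (2022).

[MS] O. McBryan, T. Spencer, Comm. Math. Phys. 53 (1977), 299.

[O1] OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint, github.com/openai/math (2026).

[O2] OpenAI, *A density-uniform condensate bound for dilute Bose gases*, preprint, github.com/openai/math (2026).

[Pf] C.-E. Pfister, Comm. Math. Phys. 79 (1981), 181.

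[Ri] T. Richthammer, Comm. Math. Phys. 274 (2007), 81.

[SS] M. Snoek, H. T. C. Stoof, *Vortex-lattice melting in a one-dimensional optical lattice*, Phys. Rev. Lett. 96 (2006).
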